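\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\Vb}{\overline V}\newcommand{\ep}{\epsilon}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Fil}{Fil}
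\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title{Reductions of modular Galois representations\\ of any slope and any tame type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every odd prime $p$, we give a closed formula for the semisimplified mod $p$ reduction of every absolutely irreducible $2$-dimensional representation of $\Gal(\overline\Q_p/\Q_p)$ that has distinct Hodge--Tate weights and becomes crystalline over a tame extension. The prime $3$ and the supercuspidal types are included.
\end{abstract}

\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

Fix an odd prime $p$. Can the mod $p$ Galois representation of a newform be read off, locally at $p$, from its filtered $\varphi$-module? In level prime to $p$ this module is given by the weight $k$ and the Hecke eigenvalue $a_p$, whose valuation $v(a_p)$ is the slope. The answer is known for small weights \cite{Br} and for slopes that are large compared with the weight \cite{BLZ,BL}. Otherwise it has been found one range of slopes at a time, partly under conditions on $p$ and $k$:
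\begin{itemize}
\item for $0<v(a_p)<1$ in \cite{BuG}, for $v(a_p)=1$ in \cite{BGR}, for $1<v(a_p)<2$ in \cite{GG,BG,GR}, and for $v(a_p)=2$ in \cite{GM};
\item for $2<v(a_p)<3$ by Nagel and Pande \cite{NP}, if $p\ge5$ and $k\ge3p+4$, outside several congruence classes of $k$ and with a condition at slope $5/2$;
\item for fractional slopes below $p-1$ and large weights, with exceptions, in \cite{BGV} (see also \cite{A}), and for the exceptional weights of the zig-zag conjecture that are $p$-adically close to a small weight in \cite{Gh}.
\end{itemize}
For arbitrary slopes there is an algorithm \cite{Ro}. There is also the ghost theorem of Liu, Truong, Xiao and Zhao \cite{LTXZ}, which for $p\ge11$ gives the slopes of the lifts of a very generic reducible representation; see \cite{Wa} for the tr\`es ramifi\'e case. The reductions of tame type in weight $2$ are due to Savitt \cite{Sa}.

We remove all hypotheses on the weight and the slope from the theorem of \cite{NP}, allow $p=3$, and extend the result to all potentially crystalline representations of tame type.

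\subsection{Parametrizing the representations and their reductions}

Normalize $v(p)=1$ and $|\cdot|=p^{-v}$. Coefficients lie in a large finite extension $E$ of $\Q_p$ with ring of integers $\cO$, and $\Vb$ denotes the semisimplified reduction of $V$ over $\overline\F_p$. We write $\omega,\omega_2$ for the fundamental characters and $\mu_\lambda$ for the unramified character with value $\lambda$ on \emph{geometric} Frobenius. The representation $\ind(\omega_2^n)$ has determinant $\omega^n$ and restricts to $\omega_2^n\oplus\omega_2^{pn}$ on inertia.

Let $h=k-1\ge1$. Up to twist, the representations in the abstract are of three kinds, each with a parameter $t$.
\begin{description}
\item[(cris)] $V=V_{k,a_p}$ with $v(a_p)>0$. On $D_{\rm cris}(V^*)$ the filtration jumps at $0$ and $h$, and $\varphi$ has characteristic polynomial $X^2-a_pX+p^h$. Let $\alpha$ be either root and put $t=1/\alpha$.
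\end{description}
For the other two, put $\pi=-p$ and $F=\Q_{p^2}(\pi^{1/(p^2-1)})$. The module $D_{{\rm cris},F}(V^*)$ has a basis $e_1,e_2$ over $\Q_{p^2}\otimes E$ with $g(e_i)=(g\pi^{\theta_i}/\pi^{\theta_i})e_i$ for $g\in\Gal(F/\Q_p)$, and its filtration jumps at $0$ and $h$.
\begin{description}
\item[(ps)] Here $\theta\in\frac1{p-1}\Z\smallsetminus\Z$, $(\theta_1,\theta_2)=(0,\theta)$ and $0<-v(t)<h$. We have $\varphi e_1=t^{-1}e_1$, $\varphi e_2=p^hte_2$ and $\Fil^h=\langle e_1-\pi^{-\theta}e_2\rangle$.
\item[(cusp)] Here $\theta\in\frac1{p+1}\Z\smallsetminus\Z$, $(\theta_1,\theta_2)=(\frac{\theta}{p-1},\frac{p\theta}{p-1})$ and $t\in\mathbb P^1(E)$. We have $\varphi e_1=e_2$, $\varphi e_2=-p^he_1$ and $\Fil^h=\langle\pi^{-\theta_1}e_1-t\pi^{-\theta_2}e_2\rangle$.
\end{description}
Define $\bar h\in\{1,\dots,p-1\}$ by $\bar h\equiv h-(p-1)(\theta_1+\theta_2)\bmod(p-1)$, with $\theta_1=\theta_2=0$ in case (cris).

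\subsection{Main Theorem}

A \emph{pair} consists of integers $1\le b\le b'\le p-1$. Given a pair and a number $N$, put, for integers $i$ and $x\neq y$,
\begin{gather*}
m_{2i+1}=b+(p-1)i,\qquad m_{2i+2}=b'+(p-1)i,\qquad \sigma_x=N+1-x,\\
[x,y]=\begin{cases}4/(x-y)^2&\text{if }x\equiv y\bmod2,\\ (\sigma_x+\sigma_y+1)^2/4&\text{otherwise.}\end{cases}
\end{gather*}
Write $z!=\Gamma(z+1)$. All quotients of factorials below are rational functions of their arguments. To $V$ and a pair with $b+b'\equiv\bar h\bmod(p-1)$ we attach $N$, an interval $X$ of integers, an integer $x_0$ and factors $\Lambda_x$.
\begin{itemize}
\item In cases (cris) and (ps), let $N=(h-b-b')/(p-1)$, $X=\{1,2,\dots\}$, $x_0=0$ and
\begin{equation}\label{eq:Lam}
\Lambda_x=p^{m_x}\binom{\sigma_x}{m_x}\Big/\binom{p\sigma_x+m_{x+1}}{m_x}.
\end{equation}
\item In case (cusp), let $N=(h-b-b'-2\theta)/(p-1)$. The integers $l_x=m_x+\theta-\sigma_x$ increase with $x$. Let $X=\{x:1\le l_x\le h\}$, let $x_0$ be the largest $x$ with $l_x\le0$, and let
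\begin{equation}\label{eq:Lamc}
\Lambda_x=(-1)^{h+1}(-p)^{m_x}\frac{(l_x-1)!\;\sigma_x!}{(h-l_x)!\;(\sigma_x+2l_x-h-1)!}.
\end{equation}
\end{itemize}
The \emph{charge} of a finite set $S\subset X$ is the number of its odd elements minus the number of its even elements, increased by $1$ if $x_0$ is odd. For $c=0,1$ put
\[
W(S)=\prod_{x\in S}\Lambda_x\prod_{\substack{x\in S,\ y\in X\smallsetminus S\\ y<x}}[x,y],
\qquad
\tau_c(t)=\sum_{S\text{ of charge }c}W(S)\,t^{|S|}.
\]
In cases (cris) and (ps), $W(S)$ is first formed as a rational function of $N$ and then evaluated. We will see that it has no pole and that $\tau_c$ is entire in $t$. In case (cusp), $\tau_c$ is a polynomial. Let
\[
R_{b,b'}=(\tau_0/\tau_1)(t)\in\mathbb P^1(E),
\]
where common zeros in $t$ are cancelled before evaluating, and $v(\infty)=-\infty$.

\begin{theorem}\label{main}
Let $p$ be odd and let $V$ be of kind \textup{(cris)}, \textup{(ps)} or \textup{(cusp)}. Let $(b,b')$ range over the pairs with $b+b'\equiv\bar h\bmod(p-1)$.
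\begin{enumerate}
\item We have $\Vb\cong\mu_\lambda\omega^{b'}\oplus\mu_{\lambda^{-1}}\omega^b$, where
\[
\overline{R}_{b,b'}=\begin{cases}\lambda,&\text{if $b<b'$ and $v(R_{b,b'})=0$,}\\ \lambda+\lambda^{-1},&\text{if $b=b'$ and $v(R_{b,b'})\ge0$.}\end{cases}
\]
\item If no pair is as in \textup{(i)}, then
\[
\Vb\cong\begin{cases}\ind(\omega_2^{b'+pb}),&\text{if $(b,b')$ minimizes $b'-b$ among the pairs with $v(R_{b,b'})>0$,}\\ \ind(\omega_2^{\bar h}),&\text{if $v(R_{b,b'})<0$ for all pairs.}\end{cases}
\]
\end{enumerate}
\end{theorem}

For small slopes only three terms matter.

\begin{corollary}\label{cor}
In case \textup{(cris)}, if $v(\alpha)\le(p-1)/3$, then $R_{b,b'}$ can be replaced by $(\alpha^2+g_2)/(\alpha g_1)$, where
\[
g_1=p^b\binom Nb\Big/\binom{pN+b'}{b},\qquad g_2=g_1\cdot p^{b'}\binom{N-1}{b'}\Big/\binom{pN+b-1}{b'}.
\]
\end{corollary}

For $b=1$ one recognizes the parameters found in \cite{BuG,BGR}. Here are two of the cases left open in \cite{NP}. Let $p\ge11$, $2<v(a_p)<3$ and $r=k-2\ge3p+2$, and choose $\alpha$ of valuation $v(a_p)$.
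\begin{itemize}
\item If $r\equiv2\bmod(p-1)$, then $\Vb\cong\ind(\omega_2^{p+2})$ for $r\equiv p+1,\,2p\bmod p^2$, and $\Vb\cong\ind(\omega_2^3)$ otherwise.
\item If $r\equiv5\bmod(p-1)$, then only the pairs $(1,5)$, $(2,4)$ and $(3,3)$ can have $v(R_{b,b'})\ge0$. The last gives a reducible $\Vb$ exactly when $v(\alpha^2+g_2)\ge v(\alpha)+3+v\binom N3$.
\end{itemize}
As an example at $p=3$, Ramanujan's $\Delta$ has $k=12$ and $a_3=252$. The only pair is $(1,2)$, with $N=4$, $\Lambda_1=6/7$ and $\Lambda_2=9/22$. Then $R_{1,2}\equiv\Lambda_2/a_3\equiv1$, which gives the expected $\omega\oplus1$.

We do not treat $p=2$ (for slopes up to $1$, see \cite{BV}), wildly ramified types, or semistable representations that are not crystalline.

\subsection{Outline}

We regard $N$ as a variable. The products $\Lambda_1\cdots\Lambda_n$ have the same zeros as the ghost coefficients of Bergdall and Pollack \cite{BP}. The remaining terms make $\tau_0$ and $\tau_1$ vanish to high order at the points $(N,t)$ that come from Steinberg representations. This is shown in Section~\ref{s:ground}, using a Cauchy-type determinant like those of \cite{BO}.

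Section~\ref{s:max} contains the main new step: these vanishing conditions determine a series with integral coefficients, up to a scalar and a small error. This is a maximum principle on the curves $\tau_0+\eta\tau_1=0$. They have infinitely many sheets over the $N$-disc, and we separate the sheets with an auxiliary variable $s$.

In Section~\ref{s:U} we apply this to the characteristic series of $U_p$ for a family of representations of $\GL_2(\Q_p)$ built as in \cite{Pa}. The abstract overconvergent forms, the rank argument at Steinberg points and the comparison of power and Mahler bases are taken from \cite{LTXZ}. Section~\ref{s:cris} deduces the crystalline case from the mod $p$ local Langlands correspondence.

Section~\ref{s:tame} obtains the other two kinds as limits of crystalline representations, of unbounded slope in case (cusp). Computing reductions by such a passage to the limit is an idea of \cite{CGY}, where it is used for semistable representations.

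\section{Groundwork}\label{s:ground}

In Sections~\ref{s:ground}--\ref{s:cris} we use \eqref{eq:Lam}. Fix a pair, let $N$ be a variable, and put $h=b+b'+(p-1)N$ and $g_n=\Lambda_1\cdots\Lambda_n$.

\subsection{Zeros and poles}

Since $p\sigma_x+m_{x+1}=\sigma_x+h-m_x$, we have $\Lambda_x=\Lambda(m_x,\sigma_x)$, where
\begin{equation}\label{eq:fact}
\Lambda(m,\sigma)=p^m\frac{\sigma!\,(\sigma+h-2m)!}{(\sigma-m)!\,(\sigma+h-m)!}.
\end{equation}
With $i=\lfloor(x-1)/2\rfloor$, put
\[
\rho_x=\Lambda_x\prod_{1\le y<x}[x,y]=\Lambda_x\Big(\frac{(N-i)!}{i!\,\sigma_x!}\Big)^2,
\quad\text{so that}\quad
W(S)=\prod_{x\in S}\rho_x\prod_{\substack{x,y\in S\\y<x}}[x,y]^{-1}.
\]
For $j\ge1$, let $h_j$ be the value of $h$ at $N=j-1$, and put
\[
\xi=N-j+1,\quad x^*=2j+1-x,\quad d_j=\#\{x\ge1:x+m_x\le j\},\quad e_j=j-d_j\ge1.
\]
Call $x$ \emph{new} (at $j$) if $d_j<x\le2j-d_j$.

\begin{lemma}\label{zeros}
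On $|N|<p$, the zeros and poles of $\Lambda_x$ lie among the points $N=j-1$ with $j\ge1$. At such a point:
\begin{enumerate}
\item $\Lambda_x$ has order $1$ for new $x\le j$, order $-1$ for new $x>j$, and order $0$ otherwise. Hence $g_n$ has order $\max(0,e_j-|n-j|)$.
\item $\rho_x$ has order $1$ for new $x$, order $2$ for $2j-d_j<x\le2j$, and order $0$ otherwise. No $W(S)$ has a pole.
\item If $x$ is new, then $\rho_x\rho_{x^*}/\xi^2$ has the value $-p^{h_j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The numerator of \eqref{eq:Lam} vanishes when $\sigma_x\in\{0,\dots,m_x-1\}$. The denominator has the factors $p\sigma_x+l$ with $m_{x+1}-m_x<l\le m_{x+1}$, where $0\le m_{x+1}-m_x<p$. So on $|N|<p$ it vanishes when $\sigma_x$ is a negative integer and $\sigma_x+h-m_x\ge0$. This forces $N\ge0$, because $m_{x+1}<px$. At $N=j-1$ we have $\sigma_{x^*}=-1-\sigma_x$ and $m_{x^*}=h_j-m_x$, so the condition reads $0\le\sigma_{x^*}<m_{x^*}$. This proves (i). Part (ii) follows, as $[x,y]$ has order $2$ for $y=x^*$ and order $0$ otherwise.

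For (iii) let $x\le j$, and mark the data of $x^*$ by a star. The factors $(N-i)!/i!$ of $x$ and $x^*$ cancel at $\xi=0$, because $i+i^*=j-1$. There remains
\[
p^{h_j}\frac{(\sigma+h-2m)!\,(\sigma^*+h-2m^*)!}{\sigma!\,\sigma^*!\ \cdot\ (\sigma^*+h-m^*)!\,(\sigma-m)!\ \cdot\ (\sigma+h-m)!\,(\sigma^*-m^*)!}.
\]
In each of the four products of two factorials, the arguments at $\xi=0$ are $n\ge0$ and $-1-n$, in this order. Now $n!\,(-1-n+\xi)!\sim(-1)^n/\xi$. So the numerator is asymptotic to $(-1)^{\sigma+h_j}/(p\xi)$, and the denominator to $(-1)^{\sigma+h_j-1}/\xi^3$.
\end{proof}

\subsection{Some combinatorial estimates}

Put $\ep_0=1/(6p+6)$ and let $\ep\in\{0,\ep_0\}$. Let $\cA_\ep$ be the ring of analytic functions over $\C_p$ on the disc $|N|\le p^\ep$, with Gauss norm $\|\cdot\|_\ep=p^{-v_\ep}$. Let $\cK_\ep$ be its field of fractions and $\cH_\ep$ the completion of $\cK_\ep$. The function $w=(1+p)^N-1$ is a coordinate on the disc, with $v_\ep(w)=1-\ep$. Put
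\[
\nu_x=m_x-\lfloor m_{x+1}/p\rfloor,\qquad L_n=\nu_1+\dots+\nu_n.
\]
Then $\nu_{x+2}-\nu_x\in\{p-2,p-1\}$ and $\nu_{x+2p}-\nu_x=(p-1)^2$. Let $\kappa=1$ if $b<b'$ and $\kappa=p^{-3/4}\in\C_p$ if $b=b'$. Put $g_n^\kappa=g_n$ for even $n$ and $g_n^\kappa=\kappa g_n$ for odd $n$.

\begin{lemma}\label{norms}
\begin{enumerate}
\item We have $v_\ep(g_n)=(1-\ep)L_n$, and $v_{\ep_0}(g_n/w^{L_n}-c_n)\ge\ep_0$ for some $c_n\in\Z_p^\times$.
\item The sequence $v_\ep(g_n^\kappa)$ is convex, and no four consecutive terms are in arithmetic progression.
\item Let $S$ have $n$ elements and charge $0$ or $1$, and write $\sum_{x\in S}x=n(n+1)/2+2q$. Then $v_\ep(W(S)/g_n)\ge q/6$. If $q>0$, then $v_0(W(S)/g_n)\ge p-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Up to a relative error of valuation at least $\ep$, we have $w=pN$, and each linear factor in the numerator of \eqref{eq:Lam} equals $N$. In the denominator, $\lfloor m_{x+1}/p\rfloor$ of the linear factors equal $pN$ in the same sense, and the others are constant units.

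(ii) The difference $\nu_{x+1}-\nu_x$ is $m_{x+1}-m_x$ or one less. If $b<b'$, it is nonnegative, and it cannot vanish twice in a row. If $b=b'$, it is $0$ or $-1$ for odd $x$ and $p-1$ for even $x$. The factor $\kappa$ changes the corresponding second differences by $3/2$ and $-3/2$, which makes them all positive.

(iii) View the odd and the even elements of $S$ as the bead positions of two partitions. They have $q$ boxes in total. Of the $2q$ factors $[x,y]$ of $W(S)$, those with $x\equiv y\bmod2$ are the inverse squares of the $q$ hook lengths. The other $q$ have valuation $-2\ep$.

Let $q'$ hook lengths be divisible by $p$. By \cite[\S2.7]{JK} they are $p$ times the hook lengths of the $p$-quotients. Hence the product of all hook lengths has valuation at most $q'+v(q'!)\le3q'/2$. Moreover, $q'$ rim hooks of length $p$ can be removed, and each removal lowers an element of $S$ by $2p$. Removing one of the remaining $q-pq'$ boxes lowers an element by $2$. Thus
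\[
(p-2)q+q'\le\sum_{x\in S}\nu_x-L_n\le(p-1)q.
\]
So the integer $v_0(W(S)/g_n)$ is at least $(p-2)q-2q'\ge(p-2-2/p)q\ge q/3$. Passing to $\ep_0$ loses at most $\ep_0(p+1)q=q/6$.
\end{proof}

\subsection{Admissible series}

Let $s$ be a further variable. Call a series
\[
F=\sum_{n\ge0}f_n(N,s)\,s^{n(n+1)/2}t^n,\qquad f_n\in\cA_{\ep_0}\langle s\rangle,
\]
\emph{admissible} if it has the following two properties.
\begin{itemize}
\item[(a)] The ratio $\|f_n\|_\ep/\|g_n\|_\ep$ is bounded in $n$, for $\ep=0$ and $\ep=\ep_0$.
\item[(b)] For $j\ge1$ and $0<|s|\le1$, the function $F$ of $(N,t)$ vanishes to order at least $e_j$ at the two \emph{Steinberg points}, given by $N=j-1$ and $p^{h_j-1}s^{2j+1}t^2=1$.
\end{itemize}
The even and odd parts in $t$ of an admissible series are admissible. We insert $s$ into $\tau_c$ by multiplying the term of $S$ by $\prod_{x\in S}s^x$. The original series is the value at $s=1$.

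\begin{lemma}\label{model}
The series $\tau_0$ and $\tau_1$ are admissible. For $t$ and $0<|s|\le1$ in an algebraic closure of $\cH_\ep$,
\begin{equation}\label{eq:max}
\max(|\tau_0|,|\kappa\tau_1|)=\max_n\|g_n^\kappa\|_\ep\,|s|^{n(n+1)/2}|t|^n.
\end{equation}
\end{lemma}

\begin{proof}
Lemmas~\ref{zeros}(ii) and \ref{norms}(iii) give (a), and show that the $n$-th coefficient has norm exactly $\|g_n\|_\ep$ for each $s$. By Lemma~\ref{norms}(ii), the right side of \eqref{eq:max} is attained at no more than three consecutive $n$. One parity occurs exactly once among them, which proves \eqref{eq:max}.

For (b), put $z_{2i+1}=i$ and $z_{2i+2}=N-i$. Then $[x,y]=(z_x-z_y)^{-2}$ for equal parities and $(z_x-z_y)^2$ otherwise. Define a matrix $\mathsf L$, indexed by $1\le x,y\le n$ for some $n\ge2j$, by
\[
\mathsf L_{xy}=s^x\rho_x\cdot\begin{cases}(z_x-z_y)^{-1}&\text{if }x\not\equiv y\bmod 2,\\1&\text{if $x,y$ are odd,}\\0&\text{if $x,y$ are even.}\end{cases}
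\]
By Cauchy's determinant formula, with a border of ones in charge $1$, the principal minor on $S$ is $W(S)\prod_{x\in S}s^x$ if $S$ has charge $0$ or $1$, and $0$ otherwise. So $\det(1+t\mathsf L)$ tends to $\tau_0+\tau_1$ as $n\to\infty$.

Divide the rows $2j-d_j<x\le2j$ by $\xi$ and multiply the same columns by $\xi$. By Lemma~\ref{zeros} the matrix becomes regular at $\xi=0$. There, a new row $x$ has $\mathsf L_{xx^*}$ as its only nonzero entry, and $\mathsf L_{xx^*}\mathsf L_{x^*x}=p^{h_j-1}s^{2j+1}$. Hence at a Steinberg point the rows $x$ and $x^*$ of $1+t\mathsf L$ are proportional. The corank is therefore at least $e_j$, and so is the order of vanishing of the determinant.
\end{proof}

\section{Vanishing conditions and a maximum principle}\label{s:max}

Throughout this section $F$ is admissible.

\subsection{The $s$-adic estimate}

Let $\Omega$ be a completed algebraic closure of $\C_p((s))$ for the $s$-adic absolute value $|\cdot|_s$, which is trivial on $\C_p$.

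\begin{lemma}\label{sadic}
Fix $j\ge1$ and expand all coefficients in $\C_p[[\xi,s]]$. For $\xi,t\in\Omega$ with $0<|\xi|_s<1\le|t|_s$, we have
\[
|F|_s\le\max(|\tau_0|_s,|\tau_1|_s)\neq0.
\]
\end{lemma}

\begin{proof}
Write $e=e_j$ and $T=(p^{h_j-1}s^{2j+1})^{1/2}t$. After multiplication by $T^{-j}s^{j^2/2}$, which we apply to all three series, $F$ becomes
\[
\sum_n p^{-n(h_j-1)/2}f_n\,s^{(n-j)^2/2}T^{n-j}.
\]
Let $\vartheta=T^{-1}$ if $|T|_s\ge1$ and $\vartheta=T$ otherwise, and put $z=\vartheta^{-1}-\vartheta$. Since $\C_p[T^{\pm1}]$ is free over $\C_p[z]$ on $1$ and $\vartheta$, the sum can be rewritten as
\[
\sum_{l\ge0}s^{l^2/2}\big(A_lz^l+B_l\vartheta z^{l-1}\big),\qquad A_l,B_l\in\C_p[[\xi,s^{1/2}]],\quad B_0=0.
\]
Modulo $s^{1/2}$, the coefficient $A_l$ is a nonzero constant times $f_{j\pm l}(N,0)$, with the plus sign if $|T|_s\ge1$.

By (b), the coefficient of $\xi^i$ is divisible by $z^{e-i}$ for $i<e$. So $\xi^{e-l}\mid A_l$ and $\xi^{e-l+1}\mid B_l$ for $l\le e$. Put
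\[
\gamma_l=\big|s^{l^2/2}\xi^{\max(0,e-l)}z^l\big|_s,\qquad\gamma=\max_l\gamma_l>0.
\]
The term with $A_l$ has absolute value at most $\gamma_l$, and the term with $B_l$ at most $|s|_s^{1/2}\gamma_{l-1}<\gamma$. Hence $|F|_s\le\gamma$.

As $\log\gamma_l$ is strictly concave, $\gamma$ is attained at one $l$ or at two consecutive ones. Choose such an $l$. If $|T|_s<1$, then $|z|_s\le|s|_s^{-j-1/2}$, so $\gamma_{j+1}\le\gamma_j$ and we may take $l\le j$. For $c\equiv j+l\bmod2$, the expansion of $\tau_c$ only involves indices of the parity of $l$. Its $A_l$ is $\xi^{\max(0,e-l)}$ times a unit, by Lemma~\ref{zeros}(i). Thus $|\tau_c|_s=\gamma$.
\end{proof}

\subsection{Sums over the sheets}

Fix $\ep$ and omit it from $\cA,\cK,\cH$. For $\eta\in\C_p^\times$ put
\[
\tau=\tau_0+\eta\tau_1=\sum a_n(N,s)\,s^{n(n+1)/2}t^n,\qquad\phi=F/\tau_0.
\]
For $x\ge1$ we have
\begin{equation}\label{eq:rescale}
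s^{x(x-1)/2}\tau(s^{-x}T)=\sum_na_n\,s^{(n-x)(n-x+1)/2}T^n\equiv a_{x-1}T^{x-1}+a_xT^x\pmod s,
\end{equation}
and likewise for $F$ and $\tau_0$. By Hensel's lemma, $\tau=\prod_{x\ge1}(1-\alpha_xt)$ over $\cK[[s]]$, with
\begin{equation}\label{eq:alpha}
\alpha_x=-\eta^{\pm1}\Lambda_xs^x+O(s^{x+1}),\qquad\phi(1/\alpha_x)\in\cK[[s]].
\end{equation}
For an integer $i\ge1$ and a polynomial $P$ over $\C_p$, let
\[
\Sigma_n=\sum_{x\le n}\alpha_x^i\,P(\phi(1/\alpha_x))\in\cK[[s]],\qquad n\le\infty.
\]

\begin{lemma}\label{traces}
\begin{enumerate}
\item Let $n$ be a vertex of the Newton polygon of $\tau|_{s=1}$ over $\cH$. Then $\Sigma_n\in\cH\langle s\rangle$. Its value at $0<|s|\le1$ is the sum of $t^{-i}P(\phi(t))$ over the $n$ smallest zeros $t$ of $\tau$ in an algebraic closure of $\cH$. These $\Sigma_n$ converge to $\Sigma_\infty$ in $\cH\langle s\rangle$.
\item We have $\Sigma_\infty\in\cA\langle s\rangle$.
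\end{enumerate}
\end{lemma}

\begin{proof}
(i) Each $a_n$ is a unit of $\cH\langle s\rangle$. So, after $T$ is scaled by a constant, the series \eqref{eq:rescale} with $x=n$ is distinguished of degree $n$ in $\cH\langle s,T\rangle$. The quotient by it is a free $\cH\langle s\rangle$-algebra of rank $n$. The trace of $t^{-i}P(\phi)$ from this algebra lies in the fraction field of $\cH\langle s\rangle$. It has the stated values, and its expansion at $s=0$ is $\Sigma_n$.

At a zero of $\tau$ we have $|\tau_0|=|\eta\tau_1|$. By \eqref{eq:max} and (a), $\tau_0$ does not vanish there and $\phi$ is bounded, uniformly in $s$ and in the zero. So the trace is bounded, and hence has no pole. For each $s$, the $x$-th smallest zero is at least as large as it is for $s=1$. This gives the convergence.

(ii) We must show that the coefficients of $\Sigma_\infty$, which lie in $\cK$, have no poles. Let $\xi$ be a local coordinate at a point of the disc, and put $\mathcal R=\C_p[[\xi,s]]$. If $g_{x-1}$ and $g_x$ do not vanish at the point, Hensel's lemma gives $\alpha_x,\phi(1/\alpha_x)\in\mathcal R$. By Lemma~\ref{zeros}(i), only the new $x$ at the points $N=j-1$ remain.

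The polynomial $\mathcal P=\prod_{x\text{ new}}(1-\alpha_xt)$ is the quotient of $\tau$ by the other factors, so it lies in $\mathcal R[t]$. Its leading coefficient is a unit times a power of $s$, because $g_{2j-d_j}/g_{d_j}$ has order $0$. The contribution of the new $x$ to $\Sigma_\infty$ is the trace of $t^{-i}P(\phi)$ from the finite free $\mathcal R[1/s]$-algebra $\mathcal R[1/s][t]/(\mathcal P)$. It lies in the fraction field of $\mathcal R$.

For $\xi\in\Omega$ with $0<|\xi|_s<1$, the roots of $\mathcal P$ satisfy $|t|_s\ge1$ and $|\tau_0|_s=|\tau_1|_s$. So the trace has absolute value at most $1$ at $\xi$, by Lemma~\ref{sadic}. By Weierstrass preparation it lies in $\mathcal R[1/s]$, as required.
\end{proof}

\subsection{The $p$-adic estimate}

\begin{proposition}\label{maxp}
Suppose $\|f_n(N,1)\|_\ep\le M\|g_n^\kappa\|_\ep$ for all $n$. Then, at $s=1$ and for all $N,t\in\C_p$ with $|N|\le p^\ep$,
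\[
|F|\le M\max(|\tau_0|,|\kappa\tau_1|).
\]
\end{proposition}

\begin{proof}
Put $s=1$. By continuity it suffices to treat a point $(N_0,t_0)$ at which $\tau_0$, $\tau_1$ and $\tau_0\partial_t\tau_1-\tau_1\partial_t\tau_0$ are nonzero. Choose $\eta$ so that $\tau$ vanishes there. Then $\partial_t\tau$ does not.

Let $1/\alpha$ run through the zeros of $\tau$ over $\cH$. By \eqref{eq:max}, $|\phi(1/\alpha)|\le M':=M\max(1,|\kappa/\eta|)$. For $l\ge0$ put
\[
Z_l=\sum_\alpha\frac{\alpha\,\phi(1/\alpha)^l}{1-\alpha t},\qquad G_l=\tau Z_l.
\]
Both lie in $\cA[[t]]$, by Lemma~\ref{traces}. Since the norm of $\cA$ is that of $\cH$, we can estimate them over $\cH$. We find that $G_l$ is entire, that $|G_l(N_0,t_0)|\le CM'^{\,l}$ with $C$ independent of $l$, and that $G_0=-\partial_t\tau$. The series
\[
\tau_0^lZ_l-F^lZ_0=\sum_\alpha\alpha\,\frac{\phi(1/\alpha)^l\tau_0^l-F^l}{1-\alpha t}
\]
is entire as well, as its summands are entire and tend to $0$. Its product with $\tau$ therefore vanishes at $(N_0,t_0)$. This says that $\phi^lG_0=G_l$ at that point. Letting $l\to\infty$ gives $|\phi|\le M'$, which is the claim.
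\end{proof}

\begin{proposition}\label{rigid}
Suppose that $F$ only has terms with $n\equiv c\bmod2$, where $c\in\{0,1\}$, and that $f_n(N,1)\in\Z_p[[w]]$ for all $n$. Then there is $u\in\Z_p$ such that, at $s=1$, we have $\|f_c-ug_c\|_0\le p^{-1}\|g_c\|_0$ and
\[
|F-u\tau_c|\le p^{-1/4}\max(|\tau_0|,|\tau_1|)\qquad\text{for $|N|\le1$ and all $t$.}
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the coefficients.} Let $M_\ep=\sup_n\|f_n(N,1)\|_\ep/\|g_n\|_\ep$. Apply Proposition~\ref{maxp} with $\ep_0$ and restrict to $|N|\le1$. Cauchy's estimates and the convexity in Lemma~\ref{norms}(ii) give
\begin{equation}\label{eq:M}
M_0\le M_{\ep_0}.
\end{equation}
This holds for any admissible series of one parity. On the other hand, $v_{\ep_0}\ge(1-\ep_0)v_0$ on $\Z_p[[w]]$, so $M_{\ep_0}\le M_0^{1-\ep_0}$. Hence $M_0\le1$, that is, $f_n(N,1)\in(p,w)^{L_n}$. By Lemma~\ref{norms}(i) there are $u_n\in\{0,\dots,p-1\}$ with
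\[
v_{\ep_0}\big(f_n(N,s)/g_n-u_n\big)\ge\ep_0
\]
at $s=1$. By (a), this persists for $s$ in a disc $\mathcal D$ around $1$ that does not depend on $n$.

\emph{Step 2: all $u_n$ with $n\equiv c$ are equal.} Work with $\ep_0$, and choose $|\eta|$ very large if $c=0$ and very small if $c=1$. The vertices of the Newton polygon of $\tau$ are then $0$ and the $n\not\equiv c$. So the indices $x$ fall into the blocks $\{n,n+1\}\smallsetminus\{0\}$ with $n\equiv c$.

Let $s\in\mathcal D$. A zero in the block of $n\geq1$ has $v(t)=-(1-\ep_0)(\nu_n+\nu_{n+1})/2$, and the zero in the block of $0$ is very small. Since $\nu_{x+2}\ge\nu_x+1$, the $n$-th term of $\tau_c$ dominates at such a zero, by a factor bounded away from $1$. Thus $|F/\tau_c-u_n|\le\delta$ there, with $\delta<1$ independent of $n$ and $s$.

Call a block \emph{bad} if $u_n\neq u_c$. As $l\to\infty$, the function $(F/\tau_c-u_c)^{(p-1)p^l}$ tends uniformly to $1$ on the bad blocks and to $0$ on the others. On the zeros of $\tau$ it is a polynomial in $\phi$. Let $\Sigma$ be the sum of the $\alpha_x$ over the bad blocks. By Lemma~\ref{traces}(i) it lies in $\cH\langle s\rangle$. By Lemma~\ref{traces}(ii), its value at any $s\in\mathcal D$ is a limit of elements of $\cA$, and so lies in $\cA$.

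The identity theorem, applied with coefficients in the Banach space $\cH/\cA$, shows that $\Sigma\in\cA\langle s\rangle$. Suppose there is a bad block, and let $x\ge2$ be the least index in one. Then \eqref{eq:alpha} gives $\Lambda_x\in\cA$. But $\Lambda_x$ has a pole at $N=x-2$, by Lemma~\ref{zeros}(i). So there is no bad block.

\emph{Step 3: the estimate.} Put $u=u_c$. For the series $F-u\tau_c$ we have $M_{\ep_0}<1$, by Step 2 and Lemma~\ref{norms}(iii). Hence $M_0<1$, by \eqref{eq:M}. Its coefficients at $s=1$ are defined over $\Q_p$, so $M_0\le p^{-1}$. Now apply Proposition~\ref{maxp} with $\ep=0$, and use $|\kappa|\le p^{3/4}$.
\end{proof}

\section{The characteristic series of $U$}\label{s:U}

Let $G=\GL_2(\Q_p)$ and $K=\GL_2(\Z_p)$. Let $I$ be the upper Iwahori subgroup, $I_1$ its pro-$p$ Sylow subgroup, $H$ the group of diagonal Teichm\"uller matrices, and $\Pi=\sm01p0$. We write $\Sym^r$ for the forms of degree $r$ in $X,Y$ over $\Z_p$, on which $\gamma$ acts by the substitution $(X,Y)\mapsto(X,Y)\gamma$. Its reduction is $V_r$. The letter $\zeta$ runs through the Teichm\"uller representatives of $\F_p$.

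\subsection{A family of representations of $G$}

Let $J=V_a\otimes\det^\beta$ with $0\le a\le p-1$ and $0\le\beta\le p-2$. Let $\chi$ be the character of $H$ on $J^{I_1}$ and $\chi'$ its conjugate under $\Pi$. Put
\[
\bar\rho(J,\lambda)=(\mu_\lambda\omega^{a+1}\oplus\mu_{\lambda^{-1}})\otimes\omega^\beta\quad(\lambda\ne0),\qquad\bar\rho(J,0)=\ind(\omega_2^{a+1})\otimes\omega^\beta.
\]
Let $Q_J$ be the direct summand of the continuous functions $C(K,\Z_p)$ whose reduction is an injective envelope of $J$. The rank of $\Hom_K(\Sym^r,Q_J)$ is the multiplicity of $J$ in $V_r$.

By injectivity, $Q_J|_I$ is the continuous induction $\Ind_H^IQ_J^0$, where $Q_J^0$ lifts $\overline Q_J^{I_1}$. Counting $J$ in the principal series of $\GL_2(\F_p)$ gives $Q_J^0=\chi\oplus\chi'$ for $1\le a\le p-2$, and $Q_J^0=\chi$ otherwise. The operator $\mathsf S_0=\sum_\zeta\sm011\zeta^{-1}$ acts on $\overline Q_J^{I_1}$ as follows. It kills $J^{I_1}$ if $a<p-1$, it maps the $\chi'$-line onto $J^{I_1}$ if $1\le a\le p-2$, and it is $-(-1)^\beta$ if $a=p-1$. See \cite{Pa} for these facts.

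Let $Q=\Ind_H^IQ^0$ be a direct sum of modules $Q_J\otimes\cO$ for distinct $J$. Let $\Pi_0$ be an involution of $Q^0$ that intertwines the action of $H$ with its $\Pi$-conjugate. Put $(\Pi q)(i)=\Pi_0\,q(\Pi^{-1}i\Pi)$ for $q\in Q$ and $i\in I$, and let $p$ act trivially. Since $G$ is the amalgam of $Kp^\Z$ and $I\Pi^\Z$ over $Ip^\Z$, this defines an action of $G$ on $Q$.

Let $\lambda_J$ be the eigenvalue of the standard Hecke operator $T$ on the line $\Hom_K(J,\overline Q)$. On $J^{I_1}$ this operator is
\[
U_0=\mathsf S_0\Pi\quad\text{if }a>0,\qquad U_0+(-1)^\beta\Pi\quad\text{if }a=0.
\]
For $f\in\Hom(\Sym^r,Q)[1/p]$ put $(f|\gamma)(P)=\gamma^{-1}f(\gamma P)$. On $I_1$-invariants define
\[
\mathsf Wf=f|\Pi,\qquad\mathsf Sf=\sum_\zeta f|\sm011\zeta,\qquad Uf=\mathsf S\mathsf Wf=\sum_\zeta f|\sm1\zeta0p.
\]
Then $\mathsf W^2=p^r$. On $I$-invariants, $(\mathsf S-p)(\mathsf S+1)=0$, and $1+\mathsf S$ maps onto the $K$-invariants. On $K$-invariants, $T=U+\mathsf W$. On an eigenspace of $H$ whose character differs from its conjugate, $\mathsf S^2=p$.

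\begin{lemma}\label{LLC}
Let $r=h-1\ge0$, $0<v(\alpha)<h$ and $\alpha^2\notin\{p^{h-1},p^h,p^{h+1}\}$. Put $a_p=\alpha+p^h/\alpha$. If $\alpha$ is an eigenvalue of $U$ on $\Hom_I(\Sym^r,Q)[1/p]$, then $\Vb_{h+1,a_p}\cong\bar\rho(J,\lambda_J)$ for one of the $J$ in $Q$.
\end{lemma}

\begin{proof}
Let $f$ be an eigenvector. Then $f'=(U+\mathsf W)f=(\alpha+\mathsf W)f$ is nonzero and $K$-invariant. We have $(1+\mathsf S)f=\alpha^{-1}(1+\mathsf S)\mathsf S\mathsf Wf=p\alpha^{-1}f'$. Hence
\[
Tf'=(1+\mathsf S)(\alpha\mathsf Wf+p^rf)=a_pf'.
\]
Let $\Theta$ be the standard lattice in $\operatorname{c-ind}_{Kp^\Z}^G(\Sym^r\otimes E)/(T-a_p)$. Suitably scaled, $f'$ gives a nonzero $G$-map $\overline\Theta\to\overline Q$. Its image contains some $J$ from the $K$-socle. So $\overline\Theta$ shares a Jordan--H\"older factor with $\operatorname{c-ind}_{Kp^\Z}^GJ/(T-\lambda_J)$.

By \cite{Be1} (see also \cite{BuG}), $\overline\Theta{}^{\rm ss}$ corresponds to $\Vb_{h+1,a_p}$ under Breuil's semisimple mod $p$ correspondence. Under that correspondence, such a factor occurs only for $\bar\rho(J,\lambda_J)$.
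\end{proof}

From now on let $a\le p-2$. We define a representation $Q(J,\lambda)$ for $\lambda\in\cO^\times$. Let $e_A\in Q_J^0$ generate the $\chi$-line.
\begin{itemize}
\item If $a\ge1$, take $Q=Q_J\otimes\cO$. Choose $e'$ on the $\chi'$-line with $\mathsf S_0e'\equiv e_A$, and put $e_B=\lambda e'$.
\item If $a=0$, add the summand for $V_{p-1}\otimes\det^\beta$. Let $e'$ generate its $Q^0$, and put $e_B=(-1)^\beta\lambda e_A+e'$. This makes sense for all $\lambda\in\cO$.
\end{itemize}
Let $\Pi_0$ exchange $e_A$ and $e_B$. In both cases all Hecke eigenvalues on the socle equal $\bar\lambda$, and
\begin{equation}\label{eq:U0}
U_0e_B\equiv0,\qquad U_0e_A\equiv\lambda e_A\pmod{e_B}.
\end{equation}
The \emph{pair of $J$} is given by $\{b,b'\}\equiv\{\beta,\beta+a+1\}\bmod(p-1)$. There are three cases, and for each we define a function $\psi_J$:
\[
\psi_J(\lambda)=\begin{cases}\lambda&\text{in case 1: }b<b',\ \beta\equiv b,\\ \lambda^{-1}&\text{in case 2: }b<b',\ \beta\equiv b',\\ \lambda+\lambda^{-1}&\text{in case 3: }b=b'.\end{cases}
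\]

\subsection{Overconvergent forms}

Let $Q=Q(J,\lambda)$ and $\langle d\rangle=d^{b+b'-1}(d^{p-1})^N$. For $f\in Q\,\widehat\otimes\,\cA_\ep\langle z\rangle$ and an integral $\gamma\in G$ with $p\nmid\gamma_{11}$ and $p\mid\gamma_{21}$, put
\[
(f|\gamma)(z)=\langle\gamma_{11}+p\gamma_{12}z\rangle\;\gamma^{-1}f\Big(\frac{\gamma_{21}/p+\gamma_{22}z}{\gamma_{11}+p\gamma_{12}z}\Big).
\]
The $I$-invariant $f$ are the \emph{forms}, and $Uf=\sum_\zeta f|\sm1\zeta0p$ is a compact operator on them.

Evaluation at $1\in I$ identifies the forms with the $H$-invariants in $Q^0\otimes\cA_\ep\langle z\rangle$. These have the orthonormal basis $z^me_A$ (for $m\geq 0$, $m\equiv\beta$) and $z^{m-1}e_B$ (for $m\ge1$, $m\equiv\beta+a+1$). We label the basis by indices $x$ with $m=m_x$. Odd $x$ have type $A$ in case 1 and type $B$ in cases 2 and 3; even $x$ have the other type. The index $x$ runs through $1,2,\dots$, together with $0$ if $\beta=0$. The degree $\deg_x$ of the basis vector does not decrease with $x$.

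We record two facts. First, modulo topologically nilpotent elements, $Uf\equiv\sum_\zeta\sm1\zeta0p^{-1}f(0)$. So the reduction of $U$ has its image in the constants, on which it acts as $U_0$.

Second, let $h=r+1$ be a positive integer. Through $f\mapsto f((X+pzY)^r)$, the forms of degree at most $r$ are an $H$-eigenspace of $\Hom_{I_1}(\Sym^r,Q)[1/p]$. They are the $I$-invariants if $N\in\Z$. By Bol's identity, $(d/dz)^h$ turns the matrix of $U$ on the quotient by these forms into $p^hU'$. Here $U'$ is the analogous operator for the action with factor $\langle d\rangle d^{-2h}$ and with $I$ acting through an extra $\det^h$. It is integral, and the first fact applies to it.

Let $s^X$ multiply the basis vector of index $x$ by $s^x$, and put
\[
C=\det(1-t\,s^XU).
\]
If $\beta\ne0$, put $C'=C$. If $\beta=0$, then $C\equiv1-\lambda t$ by \eqref{eq:U0}. Hensel's lemma then gives $C=(1-\alpha_0t)C'$ with $\alpha_0\equiv\lambda$. The coefficients of $C'$ are Laurent series in $\lambda$ converging on $|\lambda|=1$.

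\begin{lemma}\label{adm}
The coefficient of each power of $\lambda$ in $C'$ is admissible. At $s=1$, its coefficients lie in $\Z_p[[w]]$.
\end{lemma}

\begin{proof}
\emph{Property} (a). A continuous linear map $Q\to Q^0$ is given by a matrix of measures on $I$. So, after evaluation at $1$, $U$ is a matrix of integrals of operators
\[
f\mapsto\langle c_3z+c_4\rangle f\Big(\frac{c_1z+c_2}{c_3z+c_4}\Big),\qquad c_1,c_3\in p\Z_p,\quad c_2\in\Z_p,\quad c_4\in\Z_p^\times,
\]
against measures with values in $\Z_p[\lambda^{\pm1}]$. By \cite[Proposition 3.14]{LWX}, the coefficient of $\binom zm$ in the image of $\binom zn$ under such an operator lies in $(p,w)^{\max(0,m-\lfloor n/p\rfloor)}$. This stays true when each $\binom zm$ is replaced by its projection to the $\mu_{p-1}$-eigenspace of $z^m$, which is a unitriangular change of basis over $\Z_p$.

Choose $\varpi$ with $v(\varpi)=1-\ep$ and multiply the basis vector of degree $m$ by $\varpi^m$. A column of degree $n$ then has valuation at least $(1-\ep)(n-\lfloor n/p\rfloor)$. So the transposed matrix is a compact operator, and its $n$-th exterior power has valuation at least $(1-\ep)L'_n$ (or $(1-\ep)L'_{n-1}$ if $\beta=0$), where
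\[
L'_n=\sum_{x=1}^n(\deg_x-\lfloor\deg_x/p\rfloor).
\]
Now $\sum\varpi^m\binom zmY^m=\exp(z\log(1+\varpi Y))$. Since $v(\varpi)>1/(p-1)$, the substitution $Y\mapsto\varpi^{-1}\log(1+\varpi Y)$ is an automorphism of the Tate algebra. So the passage to the monomials $(\varpi z)^m/m!$ is an isometry on the dual side. The principal minors of $U$ in the monomial basis therefore obey the same bound and tend to $0$. Also, $C|_{s=1}$ can be computed in the Mahler basis, so it is defined over $\Z_p[[w]]$.

Both $L_n$ and $L_n'$ equal $\sum_{x\le n}(m_x-\lfloor m_x/p\rfloor)-\frac{p-1}{2p}n+O(1)$. This proves (a) if $\beta\ne0$. If $\beta=0$, write $C=\sum C_nt^n$. The $n$-th coefficient of $C'$ is $-\sum_{i>n}C_i\alpha_0^{n-i}$, and it has the required divisibility by $s$, norm and integrality.

\emph{Property} (b). Let $N=j-1$ and $r=h_j-1$. Put $\iota=1$ if $\beta=0$ and $\iota=0$ otherwise. The forms of degree at most $r$ have the indices $1-\iota\le x\le2j+\iota$. The operator $\mathsf W$ exchanges the lines of $z^me_A$ and $z^{r-m}e_B$, that is, of $x$ and $x^*$. So $(s^X\mathsf W)^2=p^rs^{2j+1}$, and both eigenspaces of $s^X\mathsf W$ have dimension $j+\iota$.

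The rank of $U+\mathsf W$ is the total multiplicity in $V_r$ of the weights in the socle of $\overline Q$. Filter $V_r$ by the powers of $X^pY-XY^p$. By \cite{Gl}, the $m$-th layer, with $r'=r-(p+1)m\ge0$, is $V_{r'}\otimes\det^m$ if $r'<p$. Otherwise it has the factors $V_{a'}\otimes\det^m$ and $V_{p-1-a'}\otimes\det^{m+a'}$, where $a'\equiv r'\bmod(p-1)$ and $1\le a'\le p-1$. The multiplicity is thus
\[
\#\{m\equiv\beta:r'\ge0\}+\#\{m\equiv\beta+a:r'\ge p\}.
\]
This counts the $x$ of type $A$ with $h_j>(p+1)m_x$ and the $x$ of type $B$ with $h_j\ge(p+1)m_x$. We have
\[
h_j-(p+1)m_x=(p-1)(j-x-m_x)+(m_{x+1}-m_x).
\]
The last bracket lies in $[1,p-1]$ for type $A$ and in $[0,p-2]$ for type $B$. So both conditions say $x+m_x\le j$, and the rank is $d_j+\iota$.

Hence $1-ts^XU$ has a kernel of dimension at least $e_j$ at a Steinberg point, and $C$ vanishes to that order. So does $C'$, because $|t|>1$ there.
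\end{proof}

\begin{lemma}\label{calib}
At $s=1$ and $N=-b'/(p-1)$, we have $g_1=p^b$, and the coefficient of $t$ in $C'$ is $-p^b\psi_J(\lambda)$ modulo $p^{b+1}$.
\end{lemma}

\begin{proof}
Here $pN+b'=N$, which gives $g_1=p^b$, and $h=b$. Put $r=b-1$. By \eqref{eq:U0}, the trace of $p^hU'$ is congruent to $p^b\lambda$ if $z^be_A$ is a basis vector, as in cases 1 and 3, and to $0$ in case 2.

In case 1 there are no forms of degree at most $r$. In cases 2 and 3 they are spanned by $f=z^re_B$, together with $\mathsf Wf$ if $\beta=0$. Consider the plane spanned by $f$ and $\mathsf Wf$. If $\beta\neq0$, it is the sum of two conjugate, distinct eigenspaces of $H$, which $\mathsf S$ exchanges with $\mathsf S^2=p$. If $\beta=0$, then $V_r=J$, the $K$-invariants form a line, and $\mathsf S$ has the eigenvalues $p$ and $-1$. Either way $\det\mathsf S=-p$. As $\det\mathsf W=-p^r$, we get $\det U=p^b$.

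The vector $\mathsf Wf$ evaluates to a multiple of $e_A$, so one eigenvalue of $U$ on the plane is congruent to $\lambda$. It does not occur in $C'$: it belongs to the conjugate eigenspace if $\beta\ne0$, and it is $\alpha_0$ if $\beta=0$. The other eigenvalue contributes $p^b\lambda^{-1}$ modulo $p^{b+1}$.
\end{proof}

\begin{proposition}\label{compare}
Let $s=1$, $|N|\le1$ and $t\in\C_p$. In the Gauss norm for the variable $\lambda$,
\[
\big\|C'-\tau_0+\psi_J(\lambda)\tau_1\big\|\le p^{-1/4}\max(|\tau_0|,|\tau_1|).
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{rigid} to the even and the odd part of the coefficient of each power of $\lambda$. Modulo $p$, the constants $u$ are determined by $C'(0)=1$ for the even parts. For the odd parts they are determined by Lemma~\ref{calib}, since $v_0(g_1)=b$.
\end{proof}

\section{Reducible and irreducible reductions of $V_{k,a_p}$}\label{s:cris}

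\begin{proof}[Proof of Theorem~\ref{main} in case \textup{(cris)}]
The representation $\Vb$ is locally constant in $t$ by \cite{Be2}, and so are the reductions of the $R_{b,b'}$. We may therefore discard finitely many $t$. So assume that $\alpha$ is as in Lemma~\ref{LLC} and that $(\tau_0,\tau_1)\ne(0,0)$ for every pair. Let $r=h-1$.

For $J$ with $a\le p-2$ and $a+2\beta\equiv r\bmod(p-1)$, let $\Delta_J(\lambda)$ be the determinant of $1-tU$ on $\Hom_I(\Sym^r,Q(J,\lambda))[1/p]$. It is a Laurent polynomial, and a polynomial if $a=0$. It differs from $C$ by the factor $\det(1-tp^hU')\equiv1$. By the \emph{normalized reduction} of a nonzero Laurent polynomial we mean its reduction after scaling to Gauss norm $1$. By Proposition~\ref{compare} and $|t|>1$,
\begin{equation}\label{eq:red}
\text{$\Delta_J$ has the normalized reduction of }\lambda^\iota\big(\tau_0-\psi_J(\lambda)\tau_1\big),
\end{equation}
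up to a constant. As before, $\iota=1$ if $\beta=0$ and $\iota=0$ otherwise.

(i) If $b<b'$, take $J=V_{b'-b-1}\otimes\det^b$, which is in case 1. If $b=b'$, take $J=V_{p-2}\otimes\det^b$. By \eqref{eq:red}, $\Delta_J$ has a unit root $\lambda$ with $\psi_J(\bar\lambda)=\overline R_{b,b'}$. Lemma~\ref{LLC} gives the claim.

(ii) Now the normalized reduction of every $\Delta_J$ is a monomial $\lambda^{n(J)}$. Here $n(J)=\iota$ if the pair of $J$ has $v(R_{b,b'})<0$. If $J$ is in case 1 and $v(R_{b,b'})>0$, then $n(J)=1$. For $a\ge1$ let $J'=V_{p-1-a}\otimes\det^{a+\beta}$. We claim:
\begin{equation}\label{eq:claim}
\Vb\cong\bar\rho(J,0)\quad\text{if $a=0$ and $n(J)>0$, or if $a\ge1$ and $n(J)+n(J')>0$.}
\end{equation}
If $a=0$, the polynomial $\Delta_J$ has a root of positive valuation, and Lemma~\ref{LLC} applies.

If $a\ge1$, take $Q=(Q_J\oplus Q_{J'})\otimes\cO$ and mark the vectors that belong to $J'$ by a tilde. The $\chi$-part of $Q^0$ has the basis $(e_A,\tilde e')$, and the $\chi'$-part has the basis $(e',\tilde e_A)$. Let $\Pi_0$ map the first part to the second by the matrix
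\[
\begin{pmatrix}\lambda&y\\-y&(1-y^2)/\lambda\end{pmatrix}
\]
of determinant $1$. Then $\lambda_J=\lambda_{J'}=\bar\lambda$. The determinant $\Delta(\lambda,y)$ of $1-tU$ lies in $E[\lambda^{\pm1},y]$, and $\Delta(\lambda,0)=\Delta_J\Delta_{J'}$.

Every zero $(\bar\lambda,\bar y)$ of its normalized reduction lifts to a zero of $\Delta$. By Lemma~\ref{LLC}, this can happen for only finitely many $\bar\lambda$. So the normalized reduction does not depend on $y$, and it equals $\lambda^{n(J)+n(J')}$ up to a constant. For $y=1$ the construction makes sense for all $\lambda\in\cO$, and $\Delta(\lambda,1)$ is a polynomial. It therefore has a root of positive valuation, and Lemma~\ref{LLC} proves \eqref{eq:claim}.

Suppose that $(b,b')$ minimizes $b'-b$ among the pairs with $v(R_{b,b'})>0$. Then $b<b'$, and $J=V_{b'-b-1}\otimes\det^b$ has $n(J)=1$. If $a\ge1$, the pair of $J'$ is $(b+1,b'-1)$, so $n(J')\ge0$ by minimality. Hence $\Vb\cong\bar\rho(J,0)=\ind(\omega_2^{b'+pb})$.

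If all $v(R_{b,b'})$ are negative, take $J=V_{\bar h-1}$. Then $n(J)=1$, and $n(J')\ge0$ if $a\ge1$. Hence $\Vb\cong\ind(\omega_2^{\bar h})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $L_1,L_2\ge1$, $\nu_3\ge p-1$ and $\nu_x\ge p-2$ for $x\ge4$. By Lemma~\ref{norms}, the errors $\tau_0-1-g_2t^2$ and $\tau_1-g_1t$ have norm less than $p^{-1/2}$ on the polydisc $|N|\le1$, $|t|\le|1/\alpha|$. It suffices to show that at our point they are smaller than $\max(|1+g_2t^2|,|g_1t|)$. By continuity we may assume that this maximum is not $0$.

The claim is clear unless $|g_2t^2|=1$. Up to units,
\[
g_1=p^bN\binom{N-1}{b-1},\qquad g_2=p^{b+b'-1}\binom{N-1}{b-1}\binom{N-1}{b'}.
\]
So $|g_2t^2|=1$ implies $|g_1t|\ge p^{-1/2}|N|$, which settles the case $p\nmid N$.

If $p\mid N$, then $T=p^{(b+b'-1)/2}t$ is a unit, and $1+g_2t^2\equiv1-T^2\bmod N$ by Lemma~\ref{zeros}(iii). Both errors vanish at the Steinberg points $N=0$, $T=\pm1$. Hence they are smaller than $p^{-1/2}\max(|N|,|1+g_2t^2|)$.
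\end{proof}

\section{Passing to the tame types}\label{s:tame}

\subsection{Gluing matrices}

We use the Fargues--Fontaine curve \cite{FF}. Choose a system $\pi^\flat$ of $p$-power roots of $\pi$, with stabilizer $\mathcal G_\infty$. Put $u=[\pi^\flat]$ and $Z=u/\pi$, and choose $u^{1/(p^2-1)}$ compatibly with $\pi^{1/(p^2-1)}$.

Let $\mathbf B$ and $\mathbf B'$ be the rings of functions, tensored with $E$, on the annulus $|p|^{p/2}\le|u|\le|p|^{1/2}$ and on its outer boundary $|u|=|p|^{1/2}$. The curve is obtained by gluing the two boundaries by $\varphi$, and its distinguished point is $Z=1$. Both $Z^{-1}$ and $\varphi Z$ have norm at most $p^{-1/2}$ in $\mathbf B'$. We need two results of \cite{FF}.
\begin{itemize}
\item The map $\varphi-1\colon\mathbf B\to\mathbf B'$ is surjective, since the structure sheaf has no $H^1$.
\item The modification of vector bundles defined by a weakly admissible filtered $\varphi$-module is a trivial bundle, and its global sections are the associated Galois representation.
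\end{itemize}

Let $t\neq0,\infty$. An element of $V$ is a homomorphism $f$ from $D_{{\rm cris},F}(V^*)$ to the period ring. Put $\eta_1=u^{-\theta_1}f(e_1)$ and $\eta_2=u^{-\theta_2}f(e_2)$, and multiply $\eta_2$ by $t$ in case (cusp). As a representation of $\mathcal G_\infty$,
\begin{equation}\label{eq:V}
V=\{\eta\in\mathbf B^2:\ \varphi\eta=\Phi\eta\text{ in }\mathbf B'^2,\quad\eta_1\equiv Z^\theta\eta_2\bmod(Z-1)^h\}.
\end{equation}
Here $Z^\theta$ is the binomial series at $Z=1$, and
\[
\Phi=\begin{pmatrix}t^{-1}&0\\0&p^htu^{-(p-1)\theta}\end{pmatrix}\ \text{in case (ps)},\qquad
\Phi=\begin{pmatrix}0&t^{-1}\\-p^htu^{-(p+1)\theta}&0\end{pmatrix}\ \text{in case (cusp)}.
\]
The first matrix with any \emph{integer} $\theta$ describes case (cris), provided $p^ht^2\ne1$.

Let the columns of a matrix $Y$ over $E[Z]$ be a basis of the solutions of the congruence in \eqref{eq:V}. Then $V$ is the space of $\eta\in\mathbf B^2$ with $\varphi\eta=\mathsf A\eta$, for the \emph{gluing matrix} $\mathsf A=\varphi(Y)^{-1}\Phi Y$. Multiplying $\mathsf A$ by a power of $u^{p-1}$ does not change $V$. The next lemma is a standard perturbation argument; compare \cite{KL}.

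\begin{lemma}\label{perturb}
Let $\mathsf A$ be a gluing matrix of $V$. If a gluing matrix $\mathsf A'$ of $V'$ is close enough to $\mathsf A$ in $M_2(\mathbf B')$, then $\Vb{}'\cong\Vb$.
\end{lemma}

\begin{proof}
A basis of a stable lattice in $V$ gives $\Xi\in\GL_2(\mathbf B)$ with $\varphi\Xi=\mathsf A\Xi$. Write $\Xi^{-1}\mathsf A^{-1}\mathsf A'\Xi=1+\mathsf E$. The map $\varphi-1$ has a bounded linear right inverse. So the equation $(\varphi-1)\mathsf X=\mathsf E(1+\mathsf X)$ can be solved by contraction, with $\mathsf X\to0$ as $\mathsf E\to0$.

The columns of $\Xi(1+\mathsf X)$ are a basis of $V'$. As $\mathcal G_\infty$ acts by isometries, its matrices in this basis are uniformly close to those on $V$. Finally, $\mathcal G_\infty$ maps onto the tame Galois group, through which $\Vb$ and $\Vb{}'$ factor.
\end{proof}

In particular $\Vb$ is locally constant in $t$. This includes $t=0,\infty$ in case (cusp): there one leaves $t$ in the congruence and takes a triangular $Y$. In proving Theorem~\ref{main} we may therefore assume that $t\neq0,\infty$ and that $(\tau_0,\tau_1)\ne(0,0)$ for every pair.

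\subsection{Crystalline approximations}

We build $Y$ from Pad\'e approximants to $Z^\theta$. Let $a$ and $a'-\theta$ be nonnegative integers with sum $h$, such that the sets of \emph{nodes} $\{0,1,\dots,a\}$ and $\{\theta,\theta+1,\dots,a'\}$ are disjoint. For a node $z$ let $\ell(z)=\prod(z-z')^{-1}$, the product being over the other nodes. Put
\[
y_1=\sum_{z=0}^a\ell(z)Z^z,\qquad y_2=-\sum_{z=\theta}^{a'}\ell(z)Z^z,\qquad
Y=\begin{pmatrix}y_1&Zy_1'\\Z^{-\theta}y_2&Z^{1-\theta}y_2'\end{pmatrix}.
\]
The difference $y_1-y_2$ is the divided difference of $z\mapsto Z^z$ at $h+2$ nodes, so it vanishes to order $h+1$ at $Z=1$. Thus both columns solve the congruence. The polynomial $\det Y$ has degree at most $h$, and hence equals $-\ell(0)\ell(\theta)\,\theta\,(1-Z)^h$. So the columns are a basis.

Define polynomial matrices $H_0$ and $H_\infty$ by
\[
Y=D_0H_0(Z)=D_\infty H_\infty(Z^{-1}),
\]
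where $D_0=\diag(\ell(0),-\ell(\theta))$ and $D_\infty=\diag(\ell(a)Z^a,-\ell(a')Z^{a'-\theta})$. Then
\begin{equation}\label{eq:A}
\mathsf A=\varphi(H_0)^{-1}\,\mathsf M\,H_\infty,\qquad\mathsf M=D_0^{-1}\Phi D_\infty,\qquad\det\mathsf M\in\frac{\theta}{a'-a}\,u^\Z.
\end{equation}
The last assertion follows from $\det H_0=\theta(1-Z)^h$ and $\det H_\infty=(a'-a)(1-Z^{-1})^h$. Within each set of nodes,
\begin{equation}\label{eq:ratio}
\frac{\ell(z+1)}{\ell(z)}=\frac{(z-a)(z-a')}{(z+1)(z+1-\theta)}.
\end{equation}
So the entries of $H_0$ and $H_\infty$ are hypergeometric series, with coefficients that are rational functions of $(a,a',\theta)$. Exchanging $a$ and $a'$ in these functions fixes $H_0$ and swaps the rows of $H_\infty$. This symmetry is what allows a diagonal $\Phi$ to approximate an antidiagonal one.

For $V$ we take $(a,a')=(0,\theta+h)$. Writing $*$ for a constant, we find
\[
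\mathsf M=\begin{cases}\diag(\mathsf c,*u^\delta),&\mathsf c=t^{-1},\quad\delta=h-(p-1)\theta\quad\text{(ps)},\\[3pt]
u^h\diag(\mathsf c,*u^\delta)\sm0110,&\mathsf c=t^{-1}p^{-h}\binom{\theta+h-1}{h},\quad\delta=-h-(p+1)\theta\quad\text{(cusp)}.\end{cases}
\]
Let $\tilde\theta$ be the integer in $[p^M,2p^M)$ congruent to $\theta$ modulo $p^M$. In case (ps) put $\tilde a=n=0$. In case (cusp) put $\tilde a=h+(p-1)n$, where $n$ is a positive integer that is $p$-adically close to $\theta/(p-1)$, and hence large. Take $M$ large in terms of $n$, and put
\begin{equation}\label{eq:tilde}
\tilde a'=\tilde a+p\tilde\theta+\delta,\qquad\tilde h=\tilde a+\tilde a'-\tilde\theta,\qquad
\tilde t=\mathsf c^{-1}p^{-\tilde a}\binom{\tilde a'}{\tilde a}\Big/\binom{\tilde\theta-1}{\tilde a}.
\end{equation}

\begin{lemma}\label{approx}
If $n$ is close enough to its limit and $M$ is large enough, then $0<-v(\tilde t)<\tilde h/2$, and the crystalline representation with parameters $(\tilde h,\tilde t)$ has reduction $\Vb$.
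\end{lemma}

\begin{proof}
We use the elementary estimate
\begin{equation}\label{eq:consec}
v(i!)\le v\big((d+1)\cdots(d+i)\big)\le v(i!)+\max_{1\le l\le i}v(d+l)\qquad(d\in\Z_p).
\end{equation}
Let $d$ be one of $\pm\tilde\theta$ and $\pm(p\tilde\theta+\delta)$. Modulo $p^M$ it is congruent to a fixed rational number $d_\infty\notin\Z$. We claim that
\begin{equation}\label{eq:dioph}
v(d+l)\le\log_pl+O(1)\qquad\text{for $l\ge1$ with $d+l\ne0$,}
\end{equation}
uniformly in $M$. This bound holds for $d_\infty$, which settles the case $v(d+l)<M$. In the other case $v(d_\infty+l)\ge M$. Then $p^M=O(l)$, so $d+l$ is a nonzero integer of size $O(l)$.

In case (cusp) it follows that $-v(\tilde t)=\tilde a+O(\log\tilde a)$, and in case (ps) we have $\tilde t=t$. Since $\tilde h=2\tilde a+(p-1)\tilde\theta+\delta$, the first assertion follows.

Form \eqref{eq:A} for the crystalline representation, using $(\tilde a,\tilde a',\tilde\theta)$. By \eqref{eq:ratio} and the choice of $\tilde t$,
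\[
\widetilde{\mathsf M}=u^{\tilde a}\diag(\mathsf c,*u^\delta).
\]
The triple $(\tilde a,\tilde a',\tilde\theta)$ tends $p$-adically to $(a,a',\theta)$ in case (ps) and to $(a',a,\theta)$ in case (cusp). By the determinant in \eqref{eq:A}, the constant $*$ tends to that of $\mathsf M$.

The $i$-th coefficient of an entry of $\widetilde H_0$ or $\widetilde H_\infty$ is zero or a $\Z_p$-multiple of $i!/((d+1)\cdots(d+i))$, with $d$ as above and a nonzero denominator. So its valuation is at least $-\log_p(i+1)-O(1)$. Hence the coefficientwise convergence of $\varphi(\widetilde H_0)$ and $\widetilde H_\infty$ is convergence in $\mathbf B'$. The limits are $\varphi(H_0)$ and $H_\infty$, the latter with its rows swapped in case (cusp). Thus $u^{-(p-1)n}\widetilde{\mathsf A}\to\mathsf A$, and Lemma~\ref{perturb} applies.
\end{proof}

\subsection{The limit of the formula}

\begin{proof}[Proof of Theorem~\ref{main} in cases \textup{(ps)} and \textup{(cusp)}]
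We have $\tilde h\equiv\bar h\bmod(p-1)$, so the approximations involve the same pairs as $V$. By Lemma~\ref{approx} and the crystalline case, it suffices to show that their values $\widetilde R_{b,b'}$ tend to $R_{b,b'}$ when first $M\to\infty$ and then $n$ tends to its limit.

Fix a pair, and let $N$, $\sigma_x$, $[x,y]$ and $x_0$ be the data attached to $V$. The crystalline representation has $\widetilde N=N+2n+\tilde\theta-\theta$. The crystalline series are continuous in $(N,t)$, so this finishes case (ps).

In case (cusp), as $M\to\infty$, the point $(\widetilde N,\tilde t)$ tends to a point $(N+2n,t_n)$, and $\tilde h$ tends to $h+2\varepsilon$, where $\varepsilon=(p-1)n-\theta$. We must let $\varepsilon\to0$. For $x>-2n$ let $\Lambda_{n,x}$ be the value at this point of $t$ times the crystalline factor of index $2n+x$. In the notation \eqref{eq:fact}, with $h+2\varepsilon$ in place of $h$,
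\[
\Lambda_{n,x}=t_n\Lambda(m_x+(p-1)n,\sigma_x),\qquad t_n\Lambda(\tilde a,\theta)=-\frac{\theta}{(h+\varepsilon)\,\mathsf c}.
\]
The second equation is the limit of \eqref{eq:tilde}. Divide the two, and apply the reflection formula to the factorials $(\sigma+h-2m)!$ and $(\sigma-m)!$ in \eqref{eq:fact}. This gives
\begin{equation}\label{eq:Lnx}
\Lambda_{n,x}=c(\varepsilon)\,t\,(-1)^{h+1}(-p)^{m_x}\frac{(l_x-1+\varepsilon)!\;\sigma_x!}{(h-l_x+\varepsilon)!\;(\sigma_x+2l_x-h-1)!},
\qquad c(\varepsilon)=\frac{h!\,\varepsilon!}{(h+\varepsilon)!}.
\end{equation}
Hence $\Lambda_{n,x}$ tends to $\infty$ if $x\le x_0$, to $0$ if $l_x>h$, and to $t$ times \eqref{eq:Lamc} if $x\in X$.

For $x<x'$, the quotient $\Lambda_{n,x'}/\Lambda_{n,x}$ is $\pm p^{m_{x'}-m_x}$ times a fraction. Its numerator consists of two runs of $l_{x'}-l_x$ consecutive elements of $\Z_p$. Its denominator consists of two runs of consecutive elements of $\theta+\Z$, of the same total length, whose members have size $O(1+|x|+|x'|)$. So by \eqref{eq:consec} the fraction has valuation at least $-O(\log(2+|x|+|x'|))$. Uniformly in $n$, we obtain
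\begin{equation}\label{eq:tail}
v(\Lambda_{n,x})\ge|x|/2-O(1)\quad(x>x_0),\qquad v(\Lambda_{n,x}^{-1})\ge|x|/2-O(1)\quad(x\le x_0).
\end{equation}

Divide both crystalline series by the term of the set $\{1,\dots,2n+x_0\}$. Any other set $S$ arises from this one by adding a set $2n+S^+$ and removing a set $2n+S^-$. Its term becomes
\[
\mathcal I(S^+,S^-)\prod_{x\in S^+}\Lambda_{n,x}\prod_{y\in S^-}\Lambda_{n,y}^{-1},
\]
where the product of brackets
\[
\mathcal I(S^+,S^-)=\prod_{x\in S^+}\prod_{x_0<y<x}[x,y]\cdot\prod_{y\in S^-}\prod_{y<x\le x_0}[x,y]\cdot
\frac{\prod_{x\in S^+,\,y\in S^-}[x,y]}{\prod_{\{x,y\}\subset S^+}[x,y]\prod_{\{x,y\}\subset S^-}[x,y]}
\]
does not depend on $n$. The first two factors are integral, by \eqref{eq:consec}.

Since $S$ has charge $0$ or $1$, the third factor is the square of a Cauchy determinant, possibly bordered by ones. Its entries are $(z_x-z_y)^{-1}$, with $z_x$ as in Lemma~\ref{model}. Its rows are the odd elements of $S^+$ and the even elements of $S^-$, and its columns are the remaining elements. As $N\notin\Z$, each $z_x-z_y$ is a nonzero rational number with bounded denominator and of size $O(1+|x|+|y|)$. Together with \eqref{eq:tail}, this shows that the term has valuation at least
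\[
\sum_{x\in S^+\cup S^-}\big(|x|/3-O(1)\big),
\]
uniformly in $n$.

We may therefore pass to the limit term by term. The terms that survive have $S^-=\emptyset$ and $S^+\subset X$, and they tend to $W(S^+)t^{|S^+|}$. The charge of $S$ is the charge of $S^+$ as defined in the introduction. So the two series tend to the polynomials $\tau_0$ and $\tau_1$ of case (cusp). These do not both vanish at $t$, and hence $\widetilde R_{b,b'}\to R_{b,b'}$.
\end{proof}

\end{document}
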